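\documentclass{article}
\usepackage{latexsym,amssymb,amsmath}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Cx}{\mathbb{C}^{\times}}
\begin{document}
\begin{center}
{\bf On the number of cuspidal representations which become trivial
over a solvable extension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\noindent {\bf INTRODUCTION AND NOTATION:} Throughout, $L/K$ is a
Galois extension of number fields with solvable Galois group $G.$ We
write $\Irr(G)$ for the set of irreducible characters of $G,$ $k(G)$
for its class number, $F(G)$ for its Fitting subgroup, and $F_{2}(G)$
for the preimage in $G$ of $F(G/F(G)).$ If $S$ is a finite group and
$\alpha \in H^{2}(S,\Cx),$ then $k(S,\alpha)$ is the number of simple
modules of the corresponding twisted group algebra. The Bogomolov
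multiplier $B_{0}(S)$ consists of the classes in $H^{2}(S,\Cx)$ which
restrict trivially to every Abelian subgroup.

\medskip
A \emph{cuspidal representation of degree $n$ over $K$} is a unitary
cuspidal automorphic representation $\pi$ of ${\rm
GL}_{n}(\mathbb{A}_{K}),$ taken up to isomorphism. By the work of
Arthur and Clozel [1], $\pi$ has a base change to $L,$ which is an
isobaric sum of cuspidal representations. We let $\A(L/K)$ be the set
of those $\pi,$ of all degrees, whose base change to $L$ is a sum of
trivial characters. Apart from finitely many Euler factors, we have
$$\prod_{\pi \in \A(L/K)} L(s,\pi)^{\deg \pi} = \zeta_{L}(s) =
\prod_{\chi \in \Irr(G)} L(s,\chi)^{\chi(1)}.$$ The strong Artin
conjecture for $L/K$ asserts that the two products agree term by term.

\medskip
This is proved in [1] for nilpotent $G.$ An irreducible character of
a solvable Galois group is also known to be automorphic if it has
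degree $2$ (Langlands [12], Tunnell [20]) or degree $3$ (completed by
Wang [21], following Lapid [13] and Gan [4]), and in some further
special cases. Murty [16] showed, for $K = \mathbb{Q},$ that
Selberg's conjectures would identify the two products. Proofs of the
holomorphy of Artin $L$-functions have been announced very recently
(see [15], which also discusses recent work on cyclic descent).
Holomorphy is not known to imply automorphy in general, and we make
no use of it.

\medskip
As far as we know, it has remained open whether the two products
have the same number of factors. This is a global counterpart of the
numerical local Langlands conjecture proved by Henniart [7]. We show
here that they do, for every solvable extension.

\medskip
The question is a case of the problem of determining the fibres of
solvable base change. Let $\Pi$ be a cuspidal representation over
$L,$ with stabilizer $T$ in $G.$ Clozel and Rajan [3], completing work
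of Lapid and Rogawski [14] and Rajan [17], proved that $\Pi$ is the
twist of a base change from $L^{T}$ by a $T$-invariant Hecke character
$\psi.$ The obstruction to descending $\psi$ to $L^{T}$ is a class
$\alpha_{T}(\Pi) \in H^{2}(T,\Cx),$ which depends only on $\Pi.$ They
also determined the $\pi$ whose base change is \emph{equal} to $\Pi.$
We need to count the $\pi$ whose base change \emph{contains} $\Pi.$

\medskip
Clifford theory predicts the answer, but its usual proof is not
available. When $T$ is not subnormal in $G,$ neither base change nor
automorphic induction between $L^{T}$ and $K$ is known in general.
(The construction of Harris [6] needs regular algebraic
representations.) Moreover, the cuspidal representations met over the
intermediate fields are not known to come from Galois
representations, so their obstruction classes cannot be read off from
$G.$ Nevertheless, we have:

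\medskip
\noindent {\bf THEOREM 1:} \emph{Let $\Pi$ be a cuspidal
representation over $L,$ with stabilizer $T$ in $G.$ Then exactly
$k(T,\alpha_{T}(\Pi))$ cuspidal representations over $K$ have $\Pi$ as
a constituent of their base change to $L.$ In particular,
$$|\A(L/K)| = k(G).$$}

\medskip
Since $F(G)$ is nilpotent, each $\varphi \in \Irr(F(G))$ may be
regarded as a cuspidal representation over $L^{F(G)}.$ We say that
$\pi$ lies over $\varphi$ if $\varphi$ occurs in the base change of
$\pi$ to that field.

\medskip
\noindent {\bf THEOREM 2:} \emph{Let $\varphi \in \Irr(F(G)).$}

\noindent \emph{(i) The sets $\A(L/K)$ and $\Irr(G)$ have equally many
members lying over $\varphi.$}

\noindent \emph{(ii) Let $n$ be a positive integer such that
$$n \mbox{ is prime to } |B_{0}(S)| \mbox{ for every section } S
\mbox{ of } G/F_{2}(G). \eqno(*)$$ Then the two sets have equally many
members of degree $n$ lying over $\varphi.$}

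\medskip
The $p$-part of $B_{0}(S)$ embeds in the Bogomolov multiplier of a
Sylow $p$-subgroup of $S,$ and $B_{0}$ vanishes for groups which have
an Abelian normal subgroup with cyclic quotient [2]. Hence $(*)$
holds if, for each prime $p$ dividing $n,$ the Sylow $p$-subgroups of
$G/F_{2}(G)$ are Abelian-by-cyclic. For example, it holds for all $n$
unless $[G:F_{2}(G)]$ is divisible by the fifth power of a prime.

\medskip
We shall see that each $\pi \in \A(L/K)$ becomes trivial over a unique
smallest Galois extension of $K,$ which we call its \emph{splitting
field}.

\medskip
\noindent {\bf COROLLARY 3:} \emph{There is a bijection, preserving
splitting fields, between the irreducible Artin representations of
$K$ with solvable image and the cuspidal representations over $K$
which become trivial over some solvable extension.}

\medskip
\noindent {\bf COROLLARY 4:} \emph{For every solvable $G$ and every
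prime $p,$ the sets $\A(L/K)$ and $\Irr(G)$ have equally many members
of degree $p.$}

\medskip
\noindent {\bf COROLLARY 5:} \emph{If $(*)$ holds for all $n,$ then
there is a degree-preserving bijection $\chi \mapsto \pi_{\chi}$ from
$\Irr(G)$ to $\A(L/K)$ such that $L(s,\chi)$ and $L(s,\pi_{\chi})$
have the same Euler factor at almost every prime whose Frobenius class
lies in $F(G).$}

\medskip
These bijections are obtained by counting. We do not show that they
match the remaining Euler factors, so we do not prove the strong Artin
conjecture. That conjecture implies that $(*)$ is superfluous in
Theorem 2, but we have not been able to remove it.

\medskip
Two devices in the proof are borrowed. The reduction to Abelian
subgroups is that of Artin's induction theorem, applied to commuting
pairs as in [9]. The fixed point argument which ends the proof of
Theorem 1 is modelled on Glauberman's [5].

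\begin{center}
{\bf PROOF OF THEOREM 1}
\end{center}

For $H \leq G,$ let $W_{H}$ be the Weil group of $L^{H}.$ Let $\A(H)$
be the set of cuspidal representations over $L^{H},$ and let $\I(H)$
be the set of irreducible finite-dimensional continuous unitary
representations of $W_{H}.$ By class field theory, the members of
degree $1$ of either set form the group $X(H)$ of unitary Hecke
characters of $L^{H}.$

\medskip
A \emph{family} over $L^{H}$ assigns to almost every finite place a
semisimple unramified representation of the local Weil group, of a
fixed degree. Families which agree almost everywhere are identified.
Sums, tensor products, duals, determinants, conjugation by $G,$
restriction and induction are defined for families place by place, and
they obey transitivity, the projection formula and Mackey's formula.
We write $\pi_{J}$ for the restriction of $\pi$ to a subgroup $J.$
Each member of $\A(H)$ or of $\I(H)$ gives a family, and for $\pi \in
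\A(H)$ the determinant is the central character. We call a family
\emph{automorphic} if it is a sum of members of $\A(H).$ We use the
following known results.

\medskip
\noindent (A) (Jacquet--Shalika [11], Shahidi [19].) For $\pi,\pi' \in
\A(H),$ the partial $L$-function of $\pi \otimes \pi'^{\vee}$ has a
simple pole at $s=1$ if $\pi = \pi',$ and is finite and non-zero there
otherwise.

\medskip
\noindent (B) (Arthur--Clozel [1, Chapter 3, Theorems 4.2 and 6.2];
see also [8].) If $J$ is normal of prime index in $H,$ then
restriction and induction between $J$ and $H$ take automorphic
families to automorphic families. Since $G$ is solvable, the same
follows whenever $J$ is subnormal in $H.$

\medskip
\noindent (C) (Clozel--Rajan [3, Theorem 3].) If $N \lhd H$ and $\Pi
\in \A(N)$ is $H$-invariant, then $\Pi = \tau_{N} \otimes \psi$ for
some $\tau \in \A(H)$ and some $H$-invariant $\psi \in X(N).$ The
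character $\psi$ is unique up to restrictions of members of $X(H).$

\medskip
\noindent (D) (Tate; see [18, \S 6].) For every number field $E,$ we
have\\ $H^{2}({\rm Gal}(\overline{E}/E),\mathbb{Q}/\mathbb{Z}) = 0.$

\medskip
By (A), an automorphic family determines its cuspidal constituents.
The inner product $\langle \pi,\pi' \rangle$ for which $\A(H)$ is
orthonormal is the order of the pole at $s=1$ of the partial
$L$-function of $\pi \otimes \pi'^{\vee}.$ Induction does not change
$L$-functions, so Frobenius reciprocity holds for subnormal subgroups.

\medskip
Let $N \lhd H$ and $\Pi \in \A(N).$ We write $\A(H|\Pi)$ for the set
of $\pi \in \A(H)$ such that $\Pi$ occurs in $\pi_{N},$ and we define
$\I(H|\xi)$ likewise. Thus $\A(H|\Pi)$ is the finite set of
constituents of $\Ind_{N}^{H}\Pi.$ For $\pi \in \A(H|\Pi),$ Mackey's
formula and the $H$-invariance of $\pi_{N}$ show that $\pi_{N}$ is a
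multiple of the sum of the distinct $H$-conjugates of $\Pi.$ If $H/N$
is Abelian, then for $\pi,\pi' \in \A(H)$ we have
\begin{equation}
\langle \pi_{N},\pi'_{N} \rangle = \sum_{\omega \in \Irr(H/N)} \langle
\pi \otimes \omega, \pi' \rangle,
\end{equation}
so in that case $\Irr(H/N)$ acts transitively on $\A(H|\Pi).$

\medskip
If $\xi \in \I(N)$ is $H$-invariant, it has a projective extension to
$W_{H}$ whose factor set is inflated from $H/N.$ Let $\gamma_{H}(\xi)
\in H^{2}(H/N,\Cx)$ be the class of this factor set. Ordinary Clifford
theory [10, Chapters 6 and 11] applies to $\I.$ Thus, if $\xi \in
\I(N)$ has stabilizer $T$ in $H,$ the degrees of the members of
$\I(H|\xi)$ are the numbers $[H:T]\,e \deg \xi,$ where $e$ runs
through the degrees of the irreducible projective representations of
$T/N$ with class $\gamma_{T}(\xi).$ By (D) and the
inflation-restriction sequence, every class in $H^{2}(H/N,\Cx)$ is
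$\gamma_{H}(\mu)$ for some $H$-invariant $\mu \in X(N).$

\medskip
In the situation of (C), we set $\alpha_{H}(\Pi) = \gamma_{H}(\psi).$
This class is trivial if and only if $\Pi$ \emph{extends} to $H,$ that
is, $\Pi$ is the restriction of a member of $\A(H).$ For $H$-invariant
$\mu \in X(N),$ the definition gives
\begin{equation}
\alpha_{H}(\Pi \otimes \mu) = \alpha_{H}(\Pi)\gamma_{H}(\mu), \qquad
\alpha_{H}(\Pi)^{\deg \Pi} = \gamma_{H}(\det \Pi).
\end{equation}
If $H/N$ is cyclic, then $H^{2}(H/N,\Cx)$ is trivial, so $\Pi$
extends. Our first lemma takes the place of non-normal base change.

\medskip
\noindent {\bf LEMMA 6:} \emph{Let $N \lhd H,$ and let $\tau \in
\A(H)$ be such that $\tau_{N}$ is cuspidal. If $A/N$ is an Abelian
subgroup of $H/N,$ then $\tau_{N}$ extends to $A.$}

\medskip
\noindent {\bf PROOF:} We use induction on $[H:N],$ and may suppose
that $H > N.$ Let $M/N$ be a minimal normal subgroup of $H/N.$ Then
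$\tau_{M}$ is cuspidal, and extends to $AM$ by induction. If $AM < H,$
we apply the inductive hypothesis to this extension.

So suppose that $AM = H,$ and let $C = C_{A}(M/N).$ Then $C/N$ is
central in $H/N,$ so that $C \lhd H.$ The Abelian group $A/C$ acts
faithfully and irreducibly on $M/N,$ and is therefore cyclic. Now
$\tau_{C}$ is cuspidal and $A$-invariant, so it extends to $A.$
\hfill $\Box$

\medskip
It follows that, for $H$-invariant $\Pi \in \A(N)$ and Abelian $A/N,$
the class $\alpha_{A}(\Pi)$ is the restriction of $\alpha_{H}(\Pi).$
Applying this to both $H$ and $J,$ we obtain
\begin{equation}
\alpha_{J}(\Pi)^{-1}\cdot {\rm res}_{J/N}\,\alpha_{H}(\Pi) \in
B_{0}(J/N) \qquad \mbox{whenever } N \leq J \leq H.
\end{equation}
The next lemma is a relative form of the nilpotent case treated in
[1].

\medskip
\noindent {\bf LEMMA 7:} \emph{Let $N \lhd M$ with $M/N$ nilpotent.
Let $\Pi \in \A(N)$ have stabilizer $M_{0}$ in $M,$ and write $\Pi =
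\tau_{N} \otimes \psi$ with $\tau \in \A(M_{0})$ and $\psi$ invariant
under $M_{0}.$ Then $$\xi \mapsto \Ind_{M_{0}}^{M}(\tau \otimes \xi)$$
is a bijection from $\I(M_{0}|\psi)$ to $\A(M|\Pi).$}

\medskip
\noindent {\bf PROOF:} All subgroups between $N$ and $M$ are
subnormal. Let $\sigma \in \A(M_{0}|\Pi),$ and let $\pi$ be a
constituent of $\Ind_{M_{0}}^{M}\sigma.$ Then $\langle \pi_{N},\Pi
\rangle \geq \langle \sigma_{N},\Pi \rangle,$ so that $\deg \pi \geq
[M:M_{0}]\deg \sigma.$ Hence $\pi = \Ind_{M_{0}}^{M}\sigma,$ and
$\sigma$ is the only constituent of $\pi_{M_{0}}$ lying over $\Pi.$
Every $\pi \in \A(M|\Pi)$ arises in this way. We may therefore suppose
that $M_{0} = M.$

Each $\xi \in \I(M|\psi)$ gives an irreducible projective
representation of the nilpotent group $M/N.$ Hence $\xi =
\Ind_{J}^{M}\lambda,$ where $N \leq J \leq M$ and $\lambda \in X(J)$
extends $\psi.$ So $\tau \otimes \xi = \Ind_{J}^{M}(\tau_{J} \otimes
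\lambda)$ is automorphic.

If $N \leq J \leq M$ and $\lambda,\lambda' \in X(J)$ are distinct
extensions of $\psi,$ then $\tau_{J} \otimes \lambda \neq \tau_{J}
\otimes \lambda'.$ This follows from (1), since $\tau_{J}$ remains
cuspidal on $[J,J]N.$ Mackey's formula now gives $\langle \tau \otimes
\xi,\tau \otimes \xi' \rangle = \langle \xi,\xi' \rangle$ for
$\xi,\xi' \in \I(M|\psi),$ so the $\tau \otimes \xi$ are cuspidal and
distinct. They make up $\A(M|\Pi)$ because $\Ind_{N}^{M}\Pi = \tau
\otimes \Ind_{N}^{M}\psi.$ \hfill $\Box$

\medskip
We now prove that, whenever $N \lhd H \leq G$ and $\Pi \in \A(N)$ has
stabilizer $T$ in $H,$
\begin{equation}
|\A(H|\Pi)| = k(T/N,\alpha_{T}(\Pi)).
\end{equation}
Theorem 1 is the case $N = 1,$ $H = G,$ and its last assertion follows
on taking $\Pi$ to be the trivial character.

\medskip
Recall that $k(S,\alpha)$ is the number of $\alpha$-regular classes of
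$S.$ For a cocycle $a$ representing $\alpha,$ the map $y \mapsto
a(x,y)/a(y,x)$ is a linear character of $C_{S}(x),$ which is trivial
just when $x$ is $\alpha$-regular. Hence
\begin{equation}
|S|\,k(S,\alpha) = \sum_{xy = yx} \frac{a(x,y)}{a(y,x)}.
\end{equation}
The term indexed by $(x,y)$ depends only on the restriction of
$\alpha$ to $\langle x,y \rangle.$

\medskip
Let $\X$ be a finite $H$-stable subset of $\A(N).$ For commuting $x,y
\in H/N,$ put $A/N = \langle x,y \rangle$ and $$b(x,y) = \sum_{\Pi}
\frac{a_{\Pi}(x,y)}{a_{\Pi}(y,x)},$$ where $\Pi$ runs over the
$A$-invariant members of $\X$ and $a_{\Pi}$ represents
$\alpha_{A}(\Pi).$ The function $b$ is invariant under simultaneous
conjugation. For $N \leq J \leq H,$ let $c(J)$ be the sum of $b(x,y)$
over the commuting pairs in $J/N,$ and let $f(J)$ be the number of
members of $\A(J)$ lying over some member of $\X.$ By (3) and (5),
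formula (4) for the pair $(J,N)$ implies that
\begin{equation}
[J:N]f(J) = c(J).
\end{equation}
Conversely, if $\X$ is the $H$-orbit of $\Pi,$ then (6) for $J = H$ is
(4).

\medskip
We use induction on $[H:N],$ so that (6) holds for $J < H.$ If $H/N$
is nilpotent, then (4) follows from Lemma 7. We suppose that it is
not, and let $Q = M/N$ be a minimal normal subgroup of $H/N.$

\medskip
Suppose first that $H/M$ is non-Abelian. For $M \leq J \leq H,$ apply
the inductive hypothesis to $(J,M)$ and the set of members of $\A(M)$
lying over $\X.$ This expresses $[J:M]f(J)$ as the sum, over the
commuting pairs in $J/M,$ of a function which does not depend on $J.$
In this sum and in $c(J),$ collect the pairs according to the subgroup
which they generate together with $M.$ We find that
$$[J:N]f(J) - c(J) = \sum_{M \leq A \leq J,\ A/M\ {\rm Abelian}}
e(A),$$ where the numbers $e(A)$ do not depend on $J.$ The left side
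vanishes when $J/M$ is Abelian, for then $J < H.$ By induction on
$|A|,$ every $e(A)$ is zero. Hence (6) holds for $J = H.$

\medskip
It remains to treat the case that $H/M$ is Abelian. Then $Q$ is not
central in $H/N.$ If $g \in H/N$ does not centralize $Q,$ then
$C_{Q}(g)$ is normal in $H/N,$ and so is trivial. Thus the coset $Qg,$
which is stable under conjugation, is a single $Q$-class. It follows
that the centralizer of $g$ is a complement to $Q$ in $H/N.$

Fix one such centralizer $A/N,$ which is Abelian, and put $C =
C_{A}(Q)$ and $D = MC.$ Then $C$ and $D$ are normal in $H,$ and $H/D
\cong A/C$ is cyclic, of order $m > 1$ say. Every element of $H/N$
outside $D/N$ is conjugate to an element of $A/N,$ and has the
corresponding conjugate of $A/N$ as its centralizer. There are $|Q|$
conjugates of $A,$ and any two meet in $C.$ Sorting the commuting
pairs accordingly, we get $$c(H) = c(D) + |Q|\,(c(A) - c(C)).$$ We
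know (6) for $D,$ $A$ and $C.$ After division by $[D:N],$ the equation
to be proved becomes
\begin{equation}
mf(H) - f(D) = mf(A) - f(C).
\end{equation}

\medskip
Apply the nilpotent case of (6) to $(H,D)$ and to $(A,C).$ The
quotients are cyclic, so all obstruction classes are trivial. Hence
the left side of (7) is the sum, over the pairs $(x,y) \neq (1,1)$ in
$A/C,$ of the number of members of $\A(D)$ over $\X$ fixed by $\langle
x,y \rangle.$ The right side is the same sum with $\A(C)$ in place of
$\A(D).$ As $\langle x,y \rangle$ is cyclic, it is enough to show that
for $t \in A \setminus C,$ the relation of lying over is a bijection
between the $t$-invariant members of $\A(D)$ and those of $\A(C).$

\medskip
Suppose that $t$ acts on a finite Abelian group $V$ with no
non-trivial fixed point, and acts compatibly on a transitive $V$-set.
Then $t$ fixes exactly one point of that set. Indeed, the set is a
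torsor for a quotient of $V$ by a $t$-invariant subgroup, and $t-1$ is
bijective on this quotient.

Now $t$ has no non-trivial fixed point on $D/C \cong Q$ or on
$\Irr(D/C).$ If $\sigma \in \A(D)$ is $t$-invariant, then $D/C$ is
transitive on the constituents of $\sigma_{C},$ so exactly one of them
is $t$-invariant. If $\nu \in \A(C)$ is $t$-invariant, then
$\Irr(D/C)$ is transitive on $\A(D|\nu)$ by (1), so exactly one member
of that set is $t$-invariant. This proves (7), and with it (4) and
Theorem 1.

\begin{center}
{\bf PROOF OF THEOREM 2}
\end{center}

We use (4) to compute obstruction classes on Abelian sections. The
point is that $k(S,\alpha) = |S|$ forces $\alpha = 1,$ since the
twisted group algebra then has a module of dimension $1.$

\medskip
Let $M \lhd H,$ let $H = MH_{0},$ and put $M_{0} = M \cap H_{0}.$ We
identify $H/M$ with $H_{0}/M_{0}.$ If $\xi \in \I(M_{0})$ is
$H_{0}$-invariant, we may induce a projective extension of $\xi$ from
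$W_{H_{0}}$ to $W_{H}.$ This shows that
\begin{equation}
\Ind_{M_{0}}^{M}\xi \mbox{ has a projective extension to } W_{H}
\mbox{ with class } \gamma_{H_{0}}(\xi).
\end{equation}
We need an automorphic version of this fact.

\medskip
\noindent {\bf LEMMA 8:} \emph{Let $N \leq M$ be normal subgroups of
$H,$ with $M/N$ nilpotent and $H/M$ Abelian. Let $H = MH_{0}$ with $N
\leq H_{0},$ and put $M_{0} = M \cap H_{0}.$ If $\sigma \in \A(M_{0})$
is $H_{0}$-invariant and $\Sigma = \Ind_{M_{0}}^{M}\sigma$ is
cuspidal, then $\alpha_{H}(\Sigma) = \alpha_{H_{0}}(\sigma).$}

\medskip
\noindent {\bf PROOF:} The successive normalizers of $M_{0}$ in $M$
are $H_{0}$-invariant, and end at $M.$ Inducing one step at a time, we
may suppose that $M_{0} \lhd M,$ so that $M_{0} \lhd H.$ Since
$\langle \Sigma,\Sigma \rangle = 1,$ the stabilizer of $\sigma$ in $M$
is $M_{0},$ and so its stabilizer in $H$ is $H_{0}.$

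Twisting $\Sigma$ by an $H$-invariant $\mu \in X(M),$ and $\sigma$ by
$\mu_{M_{0}},$ multiplies both classes by $\gamma_{H}(\mu).$ We may
therefore suppose that $\alpha_{H_{0}}(\sigma) = 1.$ Two applications
of (4) give $$k(H/M,\alpha_{H}(\Sigma)) = |\A(H|\Sigma)| =
|\A(H|\sigma)| = [H_{0}:M_{0}] = [H:M],$$ so that $\alpha_{H}(\Sigma)
= 1.$ \hfill $\Box$

\medskip
\noindent {\bf LEMMA 9:} \emph{Let $N \leq M$ be normal subgroups of
$H,$ with $M/N$ nilpotent and $H/M$ Abelian. Let $\tau \in \A(H)$ be
such that $\tau_{N}$ is cuspidal, and let $\psi \in X(N)$ and $\xi \in
\I(M|\psi)$ be $H$-invariant. Then $\alpha_{H}(\tau_{M} \otimes \xi) =
\gamma_{H}(\xi).$}

\medskip
\noindent {\bf PROOF:} By Lemma 7, $\tau_{M} \otimes \xi$ is cuspidal.
We use induction on $[M:N].$ Let $Z/N$ be the centre of $M/N.$
Evaluating $\psi$ on commutators of lifts to $W_{M}$ gives an
$H$-invariant bimultiplicative pairing $M/N \times Z/N \rightarrow
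\Cx.$ Let $R/N$ be the radical of its restriction to $Z/N \times Z/N.$

Suppose that $R = N.$ The kernel of the map $M/N \rightarrow
\Irr(Z/N)$ meets the centre trivially, and so is trivial. Hence $M =
Z,$ the pairing is non-degenerate, and $\xi$ is the only member of
$\I(M|\psi).$ This remains true when $\xi$ and $\psi$ are twisted by
an $H$-invariant member of $X(M),$ so we may suppose that
$\gamma_{H}(\xi) = 1.$ By Lemma 7, $\tau_{M} \otimes \xi$ is the only
member of $\A(M|\tau_{N} \otimes \psi).$ Using (4), we obtain
$$|\A(H|\tau_{M} \otimes \xi)| = |\A(H|\tau_{N} \otimes \psi)| =
|\I(H|\psi)| = |\I(H|\xi)| = [H:M].$$ By (4) again,
$\alpha_{H}(\tau_{M} \otimes \xi) = 1.$

Now suppose that $R > N.$ The members of $\I(R|\psi)$ have degree $1.$
Let $\lambda$ be one which occurs in $\xi_{R},$ let $H_{0}$ be its
stabilizer in $H,$ and put $M_{0} = M \cap H_{0}.$ Then $H = MH_{0},$
and $\xi$ is induced from an $H_{0}$-invariant $\xi_{0} \in
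\I(M_{0}|\lambda).$ The group $M_{0}/N$ is the annihilator of $R/N$
under the pairing, so $M_{0} \lhd H.$ Hence $\tau_{M_{0}}$ extends to
$H_{0},$ by Lemma 6, and the inductive hypothesis applies to $R \leq
M_{0} \leq H_{0}.$ With Lemma 8 and (8), it gives
$$\alpha_{H}(\tau_{M} \otimes \xi) = \alpha_{H_{0}}(\tau_{M_{0}}
\otimes \xi_{0}) = \gamma_{H_{0}}(\xi_{0}) = \gamma_{H}(\xi).
\eqno\Box$$

\medskip
\noindent {\bf LEMMA 10:} \emph{Let $N \lhd G$ and $M/N = F(G/N),$ and
suppose that $n$ is prime to $|B_{0}(S)|$ for every section $S$ of
$G/M.$ Let $\Pi \in \A(N)$ have degree $d$ and stabilizer $T$ in $G.$
Then the number of members of $\A(G|\Pi)$ of degree $n$ equals the
number of irreducible projective representations of $T/N$ with class
$\alpha_{T}(\Pi)$ and degree $n/(d[G:T]).$}

\medskip
\noindent {\bf PROOF:} We use induction on $[G:N],$ the case $N = G$
being trivial. Write $\Pi = \tau_{N} \otimes \psi$ with $\tau \in
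\A(T),$ as in (C). The second number in the statement is the number of
$\rho \in \I(T|\psi)$ with $d[G:T]\deg \rho = n.$

Put $M_{0} = M \cap T,$ a normal subgroup of $T.$ By Lemma 7, $$\xi
\mapsto \Sigma(\xi) = \Ind_{M_{0}}^{M}(\tau_{M_{0}} \otimes \xi)$$ is
a bijection from $\I(M_{0}|\psi)$ to $\A(M|\Pi),$ and it commutes with
the action of $T.$ An element of $G$ which takes one $\Sigma(\xi)$ to
another preserves the $M$-orbit of $\Pi,$ and so lies in $MT.$ Hence,
as $\xi$ runs over representatives of the $T$-orbits, the sets
$\A(G|\Sigma(\xi))$ partition $\A(G|\Pi),$ while the sets $\I(T|\xi)$
partition $\I(T|\psi).$ We compare these for a fixed $\xi.$

Let $U$ be the stabilizer of $\xi$ in $T.$ Then $\Sigma = \Sigma(\xi)$
has stabilizer $MU$ and degree $r = [M:M_{0}]\,d \deg \xi.$ Put
$$\delta = \alpha_{MU}(\Sigma)\,\gamma_{U}(\xi)^{-1} \in
H^{2}(U/M_{0},\Cx).$$ If $A/M_{0}$ is an Abelian subgroup of
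$U/M_{0},$ then $\tau_{M_{0}}$ extends to $A$ by Lemma 6. Lemmas 8 and
9 then give $$\alpha_{MA}(\Sigma) = \alpha_{A}(\tau_{M_{0}} \otimes
\xi) = \gamma_{A}(\xi).$$ By (3), it follows that $\delta \in
B_{0}(U/M_{0}).$

We claim also that $\delta^{r} = 1.$ Let $\eta$ be the sum of $\det
\tau$ and $d-1$ trivial characters of $W_{T}.$ The determinant of an
induced family depends only on the degree and determinant of the
family induced. Hence $\det \Sigma$ is the determinant of
$\Ind_{M_{0}}^{M}(\eta_{M_{0}} \otimes \xi).$ By (8), applied to each
summand, this representation of degree $r$ has a projective extension
to $W_{MU}$ with class $\gamma_{U}(\xi).$ Taking determinants gives
$\gamma_{MU}(\det \Sigma) = \gamma_{U}(\xi)^{r},$ and the claim
follows from (2).

The numbers $d[G:T]\deg \rho,$ for $\rho \in \I(T|\xi),$ are the
numbers $[G:MU]\,re,$ where $e$ runs through the degrees of the
irreducible projective representations of $U/M_{0}$ with class
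$\gamma_{U}(\xi).$ The degrees of the members of $\A(G|\Sigma)$ are
also multiples of $r.$ So if $r$ does not divide $n,$ then $\xi$
contributes to neither count. If $r$ divides $n,$ then $\delta = 1$ by
hypothesis, since $U/M_{0} \cong MU/M.$ The two contributions are then
equal, by the inductive hypothesis for $M$ and $\Sigma.$ \hfill $\Box$

\medskip
We can now prove Theorem 2. Put $F = F(G).$ By Lemma 7, the members of
$\A(F)$ which become trivial over $L$ are precisely the (distinct)
families of the members of $\Irr(F).$ Let $T$ be the stabilizer of
$\varphi$ in $G.$ Since $\varphi$ belongs to both $\A(F)$ and $\I(F),$
it has two obstruction classes, and we put $$\varepsilon =
\alpha_{T}(\varphi)\,\gamma_{T}(\varphi)^{-1} \in H^{2}(T/F,\Cx).$$ By
(3) and Lemma 9, with $N = 1$ and with $\tau$ and $\psi$ trivial, we
have $\varepsilon \in B_{0}(T/F).$ So (4) and (5) give
$$|\A(G|\varphi)| = k(T/F,\alpha_{T}(\varphi)) =
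k(T/F,\gamma_{T}(\varphi)) = |\I(G|\varphi)|,$$ which is (i).

\medskip
For (ii), we may suppose that $\varphi(1)$ divides $n,$ as both
numbers are zero otherwise. By Lemma 10 with $N = F,$ it suffices to
show that $\varepsilon = 1.$ Taking determinants shows that
$\varepsilon^{\varphi(1)} = 1.$ Hence we need only show that
$\varepsilon$ restricts trivially to a Sylow $p$-subgroup $P/F$ of
$T/F,$ for each prime $p$ dividing $n.$

\medskip
Write $\varphi = \tau_{F} \otimes \psi$ with $\tau \in \A(T),$ as in
(C), and let $C/F = O_{p}(T/F).$ Then $P \cap F_{2}(G) \leq C \leq P,$
so the $p$-group $P/C$ is a section of $G/F_{2}(G).$ By $(*),$ the
$p$-group $B_{0}(P/C)$ is trivial. By (3), $\tau_{C}$ extends to $P,$
and hence so does $\tau_{F}.$ Thus $\alpha_{T}(\varphi)$ restricts to
$\alpha_{P}(\varphi).$ It remains to show that $\alpha_{P}(\varphi) =
\gamma_{P}(\varphi).$

\medskip
Let $N = O_{p'}(F),$ and write $\varphi = \varphi_{1} \otimes
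\varphi_{2},$ where $\varphi_{1}$ is trivial on $O_{p}(F)$ and
$\varphi_{2}$ is trivial on $N.$ Both factors are irreducible and
$P$-invariant. The degree of $\varphi_{1}$ and the order of its
determinant are prime to $p,$ while $H^{2}(P/F,\Cx)$ is a $p$-group.
By (2) and its analogue for $\gamma,$ we have
$\alpha_{P}(\varphi_{1}) = \gamma_{P}(\varphi_{1}) = 1.$ Let $\sigma
\in \A(P)$ extend $\varphi_{1}.$ Then $\sigma_{N}$ is cuspidal, since
$\varphi_{1}$ is irreducible on the nilpotent group $N.$

Choose a $P$-invariant $\mu \in X(F)$ such that $\varphi_{2} \otimes
\mu$ extends to some $\xi \in \I(P).$ Then $\gamma_{P}(\varphi \otimes
\mu) = 1.$ Also, $\xi$ lies over the $P$-invariant character
$\mu_{N},$ and $P/N$ is a $p$-group. By Lemma 7, $\sigma \otimes \xi$
belongs to $\A(P).$ It extends $\varphi \otimes \mu,$ so that
$\alpha_{P}(\varphi \otimes \mu) = 1$ as well. Hence
$\alpha_{P}(\varphi) = \gamma_{P}(\varphi),$ and Theorem 2 is proved.

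\medskip
\noindent {\bf PROOF OF COROLLARY 3:} Let $\pi \in \A(L/K),$ and let
$N_{1},N_{2}$ be normal subgroups of $G$ on each of which $\pi$
restricts to a sum of trivial characters. Put $N = N_{1}N_{2}.$ Every
constituent of $\pi_{N}$ occurs in both $\Ind_{N_{1}}^{N}1$ and
$\Ind_{N_{2}}^{N}1.$ These have inner product $1$ by Mackey's formula,
and both contain the trivial character. So $\pi_{N}$ is a sum of
trivial characters. Since any two solvable extensions of $K$ lie in a
third, the splitting field of $\pi$ is well defined.

By Theorem 1, we have $|\A(L^{N}/K)| = k(G/N)$ for every $N \lhd G.$
M\"obius inversion over the normal subgroups shows that the number of
$\pi$ with splitting field $L$ is the number of faithful irreducible
characters of $G.$ We now let $L$ vary.

\medskip
\noindent {\bf PROOF OF COROLLARY 4:} It is enough to show, for every
solvable extension $L/K,$ that there are as many $\pi$ of degree $p$
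with splitting field $L$ as there are faithful $\chi \in \Irr(G)$ of
degree $p.$ Condition $(*)$ passes to quotients of $G.$ So if it holds
for $n = p,$ the assertion follows from Theorem 2 by M\"obius
inversion. We show that it does hold whenever such a $\pi$ or $\chi$
exists.

The restriction of $\pi$ or $\chi$ to $F = F(G)$ is then a faithful
character $\theta$ of degree $p,$ which is a multiple of the sum of a
$G$-orbit in $\Irr(F).$ Recall that $C_{G}(F) = Z(F).$ If $\theta$ is
a multiple of a linear character, then $F$ is central and $G = F.$ If
$\theta$ is a sum of $p$ distinct linear characters, then $G/F$
permutes them faithfully, so its Sylow $p$-subgroups are cyclic.
Otherwise $\theta$ is irreducible, and $G/Z(F)$ embeds in ${\rm
PGL}_{p}(\mathbb{C}).$ A finite $p$-subgroup of that group lifts to a
$p$-subgroup of ${\rm SL}_{p}(\mathbb{C}),$ which is monomial, and so
has an Abelian normal subgroup of index at most $p.$ In every case the
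Sylow $p$-subgroups of $G/F_{2}(G)$ are Abelian-by-cyclic, as
required.

\medskip
\noindent {\bf PROOF OF COROLLARY 5:} By Theorem 2, we may choose the
bijection so that $\chi$ and $\pi_{\chi}$ have the same degree and lie
over the same $G$-orbit in $\Irr(F(G)).$ Their restrictions to $F(G)$
are then the same multiple of the sum of that orbit. A prime whose
Frobenius class lies in $F(G)$ splits completely in $L^{F(G)},$ so the
Euler factors agree at almost all such primes.

\medskip
\begin{center}
{\bf REFERENCES}
\end{center}

\noindent [1] Arthur, J. and Clozel, L., \emph{Simple algebras, base
change, and the advanced theory of the trace formula}, Annals of
Mathematics Studies, {\bf 120}, Princeton, (1989).

\medskip
\noindent [2] Bogomolov, F.A., \emph{The Brauer group of quotient
spaces by linear group actions}, Math. USSR Izvestiya, {\bf 30},
(1988), 455-485.

\medskip
\noindent [3] Clozel, L. and Rajan, C.S., \emph{Solvable base change},
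J. Reine Angew. Math., {\bf 772}, (2021), 147-174; arXiv:1806.02513.

\medskip
\noindent [4] Gan, W.T., \emph{Triality and adjoint lifting for ${\rm
GL}_{3}$}, preprint.

\medskip
\noindent [5] Glauberman, G., \emph{Correspondences of characters for
relatively prime operator groups}, Canadian J. Math., {\bf 20},
(1968), 1465-1488.

\medskip
\noindent [6] Harris, M., \emph{The local Langlands conjecture for
${\rm GL}(n)$ over a $p$-adic field, $n<p$}, Invent. Math., {\bf 134},
(1998), 177-210.

\medskip
\noindent [7] Henniart, G., \emph{La conjecture de Langlands locale
num\'erique pour ${\rm GL}(n)$}, Ann. Sci. \'Ecole Norm. Sup., {\bf
21}, (1988), 497-544.

\medskip
\noindent [8] Henniart, G., \emph{Induction automorphe globale pour
les corps de nombres}, Bull. Soc. Math. France, {\bf 140}, (2012),
1-17.

\medskip
\noindent [9] Hopkins, M.J., Kuhn, N.J. and Ravenel, D.C.,
\emph{Generalized group characters and complex oriented cohomology
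theories}, J. Amer. Math. Soc., {\bf 13}, (2000), 553-594.

\medskip
\noindent [10] Isaacs, I.M., \emph{Character theory of finite groups},
Academic Press, New York, (1976).

\medskip
\noindent [11] Jacquet, H. and Shalika, J.A., \emph{On Euler products
and the classification of automorphic representations I, II}, Amer. J.
Math., {\bf 103}, (1981), 499-558 and 777-815.

\medskip
\noindent [12] Langlands, R.P., \emph{Base change for ${\rm GL}(2)$},
Annals of Mathematics Studies, {\bf 96}, Princeton, (1980).

\medskip
\noindent [13] Lapid, E.M., \emph{A note on the global Langlands
conjecture}, Documenta Math., {\bf 3}, (1998), 285-296.

\medskip
\noindent [14] Lapid, E.M. and Rogawski, J., \emph{On twists of
cuspidal representations of ${\rm GL}(2)$}, Forum Math., {\bf 10},
(1998), 175-197.

\medskip
\noindent [15] Liu, B., \emph{Two alternative proofs of Artin
holomorphy and the extended Riemann hypothesis, with applications},
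arXiv:2612.28560, (2026).

\medskip
\noindent [16] Murty, M.R., \emph{Selberg's conjectures and Artin
$L$-functions}, Bull. Amer. Math. Soc., {\bf 31}, (1994), 1-14.

\medskip
\noindent [17] Rajan, C.S., \emph{On the image and fibres of solvable
base change}, Math. Res. Letters, {\bf 9}, (2002), 499-508.

\medskip
\noindent [18] Serre, J.-P., \emph{Modular forms of weight one and
Galois representations}, in Algebraic number fields (ed. A.
Fr\"ohlich), Academic Press, London, (1977), 193-268.

\medskip
\noindent [19] Shahidi, F., \emph{On certain $L$-functions}, Amer. J.
Math., {\bf 103}, (1981), 297-355.

\medskip
\noindent [20] Tunnell, J., \emph{Artin's conjecture for
representations of octahedral type}, Bull. Amer. Math. Soc., {\bf 5},
(1981), 173-175.

\medskip
\noindent [21] Wang, J., \emph{Strong Artin conjecture for generalized
octahedral representations in ${\rm GL}_{3}$}, arXiv:2609.38231,
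(2026).
\end{document}
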